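\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{defi}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}

\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\cA{\mathcal{A}}
\def\cK{\mathcal{K}}
\def\cO{\mathcal{O}}
\def\cR{\mathcal{R}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\eps{\varepsilon}
\def\Id{\mathrm{Id}}
\def\Ld{L^2_{\mathrm{div}}}
\DeclareMathOperator{\dv}{div}

\title{Regularization by a spatially constant noise:\\ global well-posedness of ideal magnetohydrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We place the ideal incompressible MHD equations on $\T^d$ in a spatially uniform magnetic field which is a fractional noise in time, of arbitrarily small amplitude and Hurst index $H<1/(d+2)$. We prove global well-posedness for every datum of finite energy. Weak solutions are unique and conserve energy, and smooth solutions almost surely never blow up. The proof rests on an It\^o-Tanaka-Wentzell estimate for adapted random fields.
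\end{abstract}

\noindent\textbf{Keywords:} regularization by noise, magnetohydrodynamics, fractional Brownian motion.\\
\textit{AMS Mathematics Subject Classification: 60H50, 76W05 (Primary); 60G22, 35A02 (Secondary)}

\section{Introduction}

Let us start from the Euler equations on the torus $\T^d$, $d\geq2$, with the simplest transport noise:
\begin{equation}\label{euler}
\partial_tu+(u+\dot W_t)\cdot\nabla u+\nabla p=0,\qquad \dv u=0,
\end{equation}
where $W$ is a random path in $\R^d$. Fluid particles follow the SDE
\[
X_t=x+\int_0^tu(s,X_s)\,ds+W_t .
\]
If $u$ were a given deterministic field, the noise would help a great deal. For Brownian $W$, the It\^o-Tanaka trick shows that $x\mapsto\int_0^tu(s,x+W_s)\,ds$ is smoother than $u$. Flandoli, Gubinelli and Priola \cite{FGP} used this effect to solve linear transport equations with H\"older drift. For a fractional Brownian motion (fBm) of Hurst index $H$, the gain is almost $1/(2H)$ derivatives \cite{CG}.

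In \eqref{euler}, however, $u$ depends on $W$, and $u(t,x+W_t)$ solves the equation without noise. Nothing is gained. This obstruction, pointed out in \cite{FGP}, led Coutin, Duboscq and R\'eveillac \cite{CDR} to extend the trick to adapted random fields and fractional noise. The open question behind both papers is whether the effect can be carried over to a nonlinear transport equation of fluid mechanics.

We give a positive answer for ideal incompressible magnetohydrodynamics (MHD), in every dimension. The noise enters as a uniform external magnetic field $\dot W_t$:
\begin{equation}\label{mhd}
\left\{\begin{aligned}
&\partial_tu+u\cdot\nabla u+\nabla p=(b+\dot W_t)\cdot\nabla b,\\
&\partial_tb+u\cdot\nabla b=(b+\dot W_t)\cdot\nabla u,\qquad \dv u=\dv b=0 .
\end{aligned}\right.
\end{equation}
It neither injects nor dissipates energy. For $W=0$, the system contains the Euler equations (take $b=0$). Hence weak solutions are far from unique, even for smooth data \cite{DS,Wie}; see \cite{BBV} for examples with $b\neq0$. On $\R^3$, classical solutions of class $C^{1,\alpha}$ can blow up \cite{Elg}.

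Our main result, Theorem \ref{thm:main}, concerns the case where $W$ is any non-zero multiple of a fBm with
\begin{equation}\label{H}
H<\frac1{d+2}.
\end{equation}
Then every datum in $L^2$ has a unique global weak solution. This solution conserves energy, depends continuously on the datum, keeps its Sobolev regularity of any integer order for all times, and is the vanishing viscosity limit of Leray solutions.

Here is the key argument in informal terms. In the variables $z^\pm=u\pm b$ of Elsasser \cite{Els}, System \eqref{mhd} reads
\[
\partial_tz^\pm+(z^\mp\mp\dot W_t)\cdot\nabla z^\pm+\nabla p=0 .
\]
Each field is transported by the other one only, and the noise moves them in opposite directions. The Galilean change of variables $y^\pm(t,x)=z^\pm(t,x\mp W_t)$ therefore doubles the noise instead of cancelling it. With $\Pi$ the Leray projector, we get
\begin{equation}\label{eqy}
\partial_ty^\pm+\Pi\dv\big(\cT_\pm y^\mp\otimes y^\pm\big)=0,\qquad \cT_\pm f(t,x):=f(t,x\mp2W_t).
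\end{equation}
Let $\mu=d/2+1$, and let $a$ be the part of $y^-$ with frequencies of size $N$. The energy bound gives $|\nabla a|\lesssim N^\mu$. The noise travels a wavelength in a time $h=N^{-1/H}$. If $a$ were frozen on the intervals of length $h$, then $\int_0^1\nabla a(t,x-2W_t)\,dt$ would be essentially a martingale of size $N^\mu h^{1/2}$. Of course $a$ reacts to the noise, but the equation itself limits the speed of this reaction: $\|\partial_ta\|_{L^2}\lesssim N^\mu$. Freezing thus costs only $N^{2\mu}h$. Both bounds are summable over dyadic $N$ exactly under \eqref{H}. So a field of finite energy acts on the other one as if it were Lipschitz. No Malliavin derivative of the field is needed, in contrast with \cite{CDR}. This matters, since none is available for an arbitrary weak solution.

Let us compare with earlier work. For viscous three-dimensional fluids, transport noise with suitably chosen coefficients and intensity can prevent blow-up with high probability. See \cite{FL} and the recent work of Agresti \cite{Agr} for Navier-Stokes, and \cite{Luo} for MHD. For inviscid fluids, spatially rough, infinite-dimensional Kraichnan noise improves the uniqueness theory of the two-dimensional Euler equations \cite{CM,BG}, and a superlinear noise which does not preserve energy prevents blow-up \cite{BMX}. Non-uniqueness for the three-dimensional Euler equations survives smooth transport noise \cite{HLP}. We know of no published three-dimensional inviscid fluid system for which an energy-preserving noise gives almost sure global well-posedness for all data of finite energy.

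Several ideas come from elsewhere. That a uniform magnetic field, unlike a uniform velocity, weakens the nonlinear interactions is the basis of Kraichnan's theory of MHD turbulence \cite{Kra}. For a constant field, Bardos, Sulem and Sulem \cite{BSS} turned this into global existence for small, smooth, localized data in the whole space. The closest results in mechanism are those of Chouk, Gubinelli and their coauthors on dispersive equations with modulated dispersion \cite{CGLLO}, and of Harang and Mayorcas \cite{HM}, who insert an irregular path in the interaction kernel of a particle system. In \eqref{eqy} the oscillation does not recover the derivative falling on the transported field, so the problem remains quasilinear. We deal with this, and with the pressure, in Lagrangian coordinates, in the spirit of \cite{EM}. Our martingale argument belongs to the line of \cite{Dav,CG,Le,Ger}.

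The paper is organized as follows. Section \ref{sec:not} fixes the notations. The results are stated in Section \ref{sec:main}, together with the It\^o-Tanaka-Wentzell estimate (Theorem \ref{thm:IT}). Section \ref{sec:app} applies this estimate to the MHD equations, and Section \ref{sec:IT} proves it.

\section{Notations and preliminaries}\label{sec:not}

\subsection{General notations}

We fix $d\geq2$ and an arbitrary $T>0$, and set $\T^d=(\R/2\pi\mathbb Z)^d$. The norm of $L^p(\T^d)$ is $\|\cdot\|_p$, and $\Ld$ is the space of divergence-free vector fields in $L^2$. We write $Q=\nabla\Delta^{-1}\dv$ and $\Pi=\Id-Q$. Both are bounded on $L^2$ and on the H\"older spaces $C^\beta=C^\beta(\T^d)$, $0<\beta<1$. For a family $\cR=(\cR_j)_{j\leq d}$ of vector fields, $\dv\cR=\sum_j\partial_j\cR_j$, and $v\otimes w=(v^jw)_{j\le d}$. The $\gamma$-H\"older seminorm of a path on an interval $I$ is $[\,\cdot\,]_{\gamma,I}$.

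The letters $L,M,N$ denote elements of $\{1,2,4,\dots\}$. Let $\chi:\R^d\to[0,1]$ be smooth and even, equal to $1$ for $|k|\leq1$ and to $0$ for $|k|\geq2$. Let $S_N$ be the Fourier multiplier $\chi(k/N)$. Set $\Delta_1=S_1$ and $\Delta_N=S_N-S_{N/2}$ for $N\geq2$. We use freely the Bernstein inequalities
\begin{gather*}
\|\nabla^j\Delta_Nf\|_\infty\leq CN^j\sum_k|\widehat{\Delta_Nf}(k)|\leq CN^{j+d/2}\|\Delta_Nf\|_2,\\
\|\Delta_Nf\|_2\leq CN^{d/2}\|f\|_1,\qquad \|\Delta_Nf\|_\infty\leq CN^{d/p}\|\Delta_Nf\|_p .
\end{gather*}

\subsection{The fractional Brownian motion}

Let $(\Omega,\mathcal F,(\mathcal F_t),\P)$ satisfy the usual conditions and carry a two-sided $d$-dimensional $(\mathcal F_t)$-Brownian motion $B$. The filtration may be larger than that of $B$. We write $\E_s=\E[\,\cdot\,|\mathcal F_s]$. For $\sigma\neq0$, set
\begin{equation}\label{fbm}
W_t=\sigma\int_{-\infty}^t\big[(t-r)^{H-1/2}-(-r)_+^{H-1/2}\big]\,dB_r .
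\end{equation}
Given $\mathcal F_s$, the vector $W_t$ is Gaussian with covariance $\frac{\sigma^2}{2H}(t-s)^{2H}\Id$. Hence
\begin{equation}\label{lnd}
\big|\E_se^{ik\cdot W_t}\big|=\exp\Big(-\frac{\sigma^2}{4H}|k|^2(t-s)^{2H}\Big),\qquad 0\leq s\leq t .
\end{equation}

\subsection{Slowly varying random fields}\label{sec:slow}

Recall that $\mu=d/2+1$. A number $\kappa>\mu$ will be fixed in Section \ref{sec:main}, and we set
\[
\eps=\frac{\kappa-\mu}4,\qquad \alpha=\frac12+\frac1{2\kappa},\qquad\gamma=\frac12+\frac\eps{2\kappa},\qquad h_N=N^{-2\kappa}.
\]
Then $\alpha,\gamma\in(1/2,1)$ and
\begin{equation}\label{hN}
h_N^{1/2}=Nh_N^\alpha=N^{-\kappa}.
\end{equation}

\begin{defi}
A field is a weakly continuous map $t\mapsto f_t$ from $[0,T]$ to $L^2(\T^d)$, possibly vector-valued. A random field is adapted if its Fourier coefficients are.
\begin{itemize}
\item[(i)] For an interval $I$ and $n\in\mathbb Z$, we set
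\[
|f|_{N,I}=\sup_{s\in I}\|\Delta_Nf_s\|_2+N^\kappa\sup_{\substack{s,s'\in I\\|s-s'|\leq h_N}}\|\Delta_N(f_s-f_{s'})\|_2,\qquad
\|f\|_{\cS^n_t}=\sup_NN^n|f|_{N,[0,t]} .
\]
\item[(ii)] $\cK_R$ is the set of adapted divergence-free vector fields $a$ such that, almost surely,
\[
\|a_t\|_2\leq R,\qquad\|\Delta_N(a_t-a_s)\|_2\leq RN^\mu|t-s|\qquad\text{for all }s,t,N .
\]
\end{itemize}
\end{defi}

The seminorm $|f|_{N,I}$ is subadditive over adjacent intervals, and $\|a\|_{\cS^0_T}\leq2R$ on $\cK_R$. By Bernstein's inequality, for an adapted divergence-free field $w$,
\begin{equation}\label{inK}
\partial_tw+\Pi\dv(v\otimes w)=0,\quad \sup_t\big(\|v_t\|_2\vee\|w_t\|_2\big)\leq R_0\quad\Longrightarrow\quad w\in\cK_{C(1+R_0^2)} .
\end{equation}

\subsection{Young integrals}

We recall the sewing lemma \cite[Chapter 4]{FH}. Let $\Theta_{s,t}$ be continuous with values in a Banach space, and suppose that $\|\Theta_{s,t}-\Theta_{s,r}-\Theta_{r,t}\|\leq K(t-s)^\zeta$ for $s\leq r\leq t$, with $\zeta>1$. Then the Riemann sums of $\Theta$ over $[s,t]$ converge, and their limit is within $C_\zeta K(t-s)^\zeta$ of $\Theta_{s,t}$.

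Given $\eta\in(0,1]$, an interval $I$ of length at most $\eta$ and $E\in\{L^2,C^\beta\}$, we set
\[
\|F\|_{I,E}=\sup_{t\in I}\|F_t\|_E+\eta^\gamma\sup_{s\neq t\in I}\frac{\|F_t-F_s\|_E}{|t-s|^\gamma}.
\]
Since $2\gamma>1$ and $C^\beta\cdot E\subset E$, the sewing lemma gives Young's inequality. For $A,F$ of class $C^1$ in time and $s\in I$,
\begin{equation}\label{young}
\|AF\|_{I,E}+\Big\|\int_s^\cdot A\,dF\Big\|_{I,E}+\Big\|\int_s^\cdot dA\,F\Big\|_{I,E}\leq C\|A\|_{I,C^\beta}\|F\|_{I,E},
\end{equation}
where $C$ does not depend on $I$ or $\eta$.

\section{Main result}\label{sec:main}

We work under one of the two following assumptions.

\begin{assumption}\label{A1}
$W$ is given by \eqref{fbm} with $\sigma\neq0$ and $0<H<1/(d+2)$. We then fix $\kappa\in(\mu,\frac1{2H})$.
\end{assumption}

\begin{assumption}\label{A2}
$W$ is a deterministic continuous path with $W_0=0$, and for some $\rho>d+2$,
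\[
\Big|\int_s^te^{ik\cdot W_r}dr\Big|\leq C|k|^{-\rho}(t-s)^{1/2},\qquad k\in\mathbb Z^d\setminus\{0\},\quad0\leq s\leq t\leq T .
\]
We then fix $\kappa=\rho/2$ and take $\Omega$ to be a single point.
\end{assumption}

\begin{defi}\label{def:sol}
A weak solution of \eqref{mhd} is a pair $(u,b)$ of adapted divergence-free fields such that $y^\pm(t,x)=(u\pm b)(t,x\mp W_t)$ almost surely solve \eqref{eqy} in the sense of distributions. More generally, we say that $y=(y^+,y^-)$ has stress $\cR=(\cR^+,\cR^-)$ on $[0,\tau]$ if $\cR\in L^1((0,\tau)\times\T^d)$ and, on this interval,
\[
\partial_ty^\pm+\Pi\dv\big(\cT_\pm y^\mp\otimes y^\pm+\cR^\pm\big)=0 .
\]
\end{defi}

For smooth $W$ this is the usual notion of weak solution. We require neither an energy inequality nor any moment bound.

Adding a viscosity $\nu_1\Delta u$ and a resistivity $\nu_2\Delta b$ to the right-hand sides of \eqref{mhd} amounts to the stress $\cR^\pm_j=-(\nu_1\partial_ju\pm\nu_2\partial_jb)(t,x\mp W_t)$. By a \emph{Leray solution} we mean an adapted solution of this system such that, for all $t$,
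\[
\|u_t\|_2^2+\|b_t\|_2^2+2\int_0^t\big(\nu_1\|\nabla u_s\|_2^2+\nu_2\|\nabla b_s\|_2^2\big)\,ds\leq\|u_0\|_2^2+\|b_0\|_2^2 .
\]

\begin{theorem}\label{thm:main}
Let Assumption \ref{A1} hold, and let $u_0,b_0\in\Ld$ be deterministic.
\begin{itemize}
\item[(i)] System \eqref{mhd} has exactly one weak solution on $[0,T]$ with datum $(u_0,b_0)$. It is adapted to the completed filtration of $W$. Almost surely, it belongs to $C([0,T];L^2)$ and conserves the energy $\|u\|_2^2+\|b\|_2^2$ and the cross helicity $\int u\cdot b\,dx$.
\item[(ii)] If the data converge in $L^2$, the solutions converge in probability in $C([0,T];L^2)$.
\item[(iii)] If $u_0,b_0\in H^n$ for an integer $n\geq1$, then $u,b\in L^\infty(0,T;H^n)$ almost surely. In particular, smooth data give solutions in $C([0,T];C^\infty(\T^d))$.
\item[(iv)] As $\nu_1,\nu_2\to0$, any family of Leray solutions with datum $(u_0,b_0)$ converges to $(u,b)$ in probability in $C([0,T];L^2)$, and the dissipated energy tends to $0$ in probability.
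\end{itemize}
\end{theorem}

As $T$ is arbitrary, the solution is global. For rougher paths, probability can be dispensed with.

\begin{theorem}\label{thm:path}
Under Assumption \ref{A2}, statements (i)--(iv) hold deterministically. In particular, if $W$ is given by \eqref{fbm} with $H<1/(2d+4)$, they hold for all data simultaneously outside a single null set, and uniqueness holds path by path, without any adaptedness condition.
\end{theorem}

The second assertion follows from the first. Indeed, by \cite{CG}, almost every path of a fBm satisfies the bound of Assumption \ref{A2} for every $\rho<1/(2H)$.

\begin{remark}
Condition \eqref{H} reads $\frac1{2H}-1-\frac d2>0$. This is the condition on the exponents under which \cite{CG,CDR} solve a finite-dimensional SDE with a \emph{given} drift in $L^2$. We do not claim that it is optimal. For the scaling $z\mapsto\lambda^{1/H-1}z(\lambda^{1/H}t,\lambda x)$, the energy is subcritical as soon as $H<2/(d+2)$, and our proof does not reach the range $1/(d+2)\leq H<2/(d+2)$. It does not cover Brownian noise.
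\end{remark}

The noise is used only through the following It\^o-Tanaka-Wentzell estimate.

\begin{theorem}\label{thm:IT}
Let Assumption \ref{A1} or \ref{A2} hold, and let $2\le m<\infty$. Let $f$ be an adapted field, $\xi$ a continuous adapted process in $\R^d$, and $\tau\leq T$ a stopping time. For all $N$, $0\leq s\leq t\leq T$ and $\vartheta\in[0,\kappa]$,
\begin{multline*}
\Big\|\int_{s\wedge\tau}^{t\wedge\tau}\Delta_Nf_r(\xi_r\mp2W_r)\,dr\Big\|_{L^m(\Omega)}\\
\leq C\,N^{\frac d2-\kappa+\vartheta}\,(t-s)^{\frac12+\frac\vartheta{2\kappa}}\,\Big\|\big(1+[\xi]_{\alpha,[0,\tau]}\big)\,|f|_{N,[0,\tau]}\Big\|_{L^m(\Omega)} .
\end{multline*}
The constant depends only on $d,T,m,\kappa$ and the parameters of the assumption.
\end{theorem}

The proof is given in Section \ref{sec:IT}.

\section{Application to the MHD equations}\label{sec:app}

Either assumption is in force in this section. We first study the linear equation with a mollified transporting field.

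\subsection{Averaging along the flow}\label{sec:flow}

Fix $R\geq1$, two fields $a,\tilde a\in\cK_R$, a cut-off $M$ and $\cT\in\{\cT_+,\cT_-\}$. \emph{Constants may depend on $R$, but never on $a$, $\tilde a$ or $M$.} For $\theta\in[0,1]$, let
\[
v^\theta=\cT S_M\big((1-\theta)a+\theta\tilde a\big),\qquad X^\theta_t(x)=x+\int_0^tv_r^\theta(X_r^\theta(x))\,dr .
\]
The field $v^\theta$ is continuous in time, smooth in space and divergence-free. So $X^\theta$ is an adapted flow of measure-preserving diffeomorphisms of $\T^d$.

Let $\cO=[0,1]\times\T^d$ be the domain of $(\theta,x)$. Choose $\beta\in(0,1/2)$ and $m>2\kappa/\eps$ such that
\begin{equation}\label{beta}
(2\mu+4)\Big(\beta+\frac{d+1}m\Big)\leq\frac\eps2 .
\end{equation}
In this subsection and the next, $f$ denotes an adapted field with Fourier support in $\{|k|\leq2M\}$. We set
\begin{align*}
\cA_t(f)&=\|f\|_{\cS^{-1}_t}+\sup_N\ \sup_{0\leq s<s'\leq t}\frac{N^\eps}{(s'-s)^\gamma}\Big\|\int_s^{s'}(\cT\Delta_Nf)_r(X^\theta_r(x))\,dr\Big\|_{L^m(\cO)},\\
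\Upsilon_t&=1+\sup_{(\theta,x)\in\cO}[X^\theta(x)]_{\alpha,[0,t]},\\
\Xi_t&=\Upsilon_t+\cA_t(\nabla S_Ma)+\cA_t(\nabla S_M\tilde a)+\cA_t(S_M(\tilde a-a)).
\end{align*}
These processes are adapted and non-decreasing, and $\Xi_0\leq C$. They are continuous, because only finitely many $N$ contribute and the H\"older seminorms are those of Lipschitz paths.

\begin{lemma}\label{lem:prob}
For every stopping time $\tau\leq T$,
\begin{equation}\label{Af}
\|\cA_\tau(f)\|_{L^m(\Omega)}\leq C\,\big\|\Upsilon_\tau\|f\|_{\cS^{-1}_\tau}\big\|_{L^m(\Omega)} .
\end{equation}
Moreover, $\E\,\Xi_T\leq C$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{thm:IT} with $\xi=X^\theta(x)$ and $\vartheta=2\eps$, and use $|f|_{N,[0,\tau]}\leq N\|f\|_{\cS^{-1}_\tau}$. By Fubini's theorem, the increment over $[s,t]$ of $\int_0^{\cdot\wedge\tau}(\cT\Delta_Nf)_r(X_r^\theta)\,dr$ is bounded in $L^m(\Omega;L^m(\cO))$ by $N^{-2\eps}(t-s)^{\gamma+\eps/(2\kappa)}$ times the right-hand side of \eqref{Af}. As $\eps/(2\kappa)>1/m$, Kolmogorov's theorem and a summation over $N$ give \eqref{Af}.

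The three fields appearing in $\Xi$ are bounded by a constant in $\cS_T^{-1}$. So it remains to bound $\Upsilon_T$ in $L^m(\Omega)$. Let $V^\theta_{s,t}=\int_s^tv_r^\theta\,dr$. For $\theta\in\{0,1\}$, apply Theorem \ref{thm:IT} with exponent $2m$, constant $\xi=x$, and $\vartheta=1+2\eps$ or $\vartheta=2\eps$. Integrate in $x$, and pass from $L^{2m}(\T^d)$ to $L^\infty$ at the cost $N^{d/(2m)}\leq N^\eps$. This gives
\begin{align*}
\big\|\,\|\Delta_NV^\theta_{s,t}\|_\infty\big\|_{L^{2m}(\Omega)}&\leq CN^{-\eps}(t-s)^{\alpha+\eps/\kappa},\\
\big\|\,\|\nabla\Delta_NV^\theta_{s,t}\|_\infty\big\|_{L^{2m}(\Omega)}&\leq CN^{-\eps}(t-s)^{\gamma+\eps/(2\kappa)} .
\end{align*}
By Kolmogorov's theorem, and since $V^\theta$ is affine in $\theta$, there is a random variable $K\geq1$ with $\E K^{2m}\leq C$ such that, for all $\theta$ and $s\le t$,
\[
\|V_{s,t}^\theta\|_\infty\leq K(t-s)^\alpha,\qquad\|\nabla V_{s,t}^\theta\|_\infty\leq K(t-s)^\gamma .
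\]
Let $\xi=X^\theta(x)$. The Riemann sums of $V^\theta_{s,t}(\xi_s)$ converge to the increments of $\xi$, and $\alpha+\gamma>1$. The sewing lemma yields, for every interval $I$,
\[
[\xi]_{\alpha,I}\leq K+CK|I|^\gamma[\xi]_{\alpha,I}.
\]
Thus $[\xi]_{\alpha,I}\leq2K$ when $|I|\leq(2CK)^{-1/\gamma}$. Putting such intervals together, we get $\Upsilon_T\leq CK^{1+(1-\alpha)/\gamma}\leq CK^2$.
\end{proof}

From here to the end of Section \ref{sec:lin}, the arguments are pathwise. For $I=[t_0,t_1]$, we denote by $\Phi_t=X_t^\theta\circ(X^\theta_{t_0})^{-1}$ the flow restarted at $t_0$, and by $J=\nabla\Phi$ its Jacobian matrix.

\begin{lemma}\label{lem:flow}
For every $\Lambda\geq1$ there is $\eta_\Lambda\in(0,1]$ with the following property. If $|I|\leq\eta\leq\eta_\Lambda$ and $\Xi_{t_1}\leq\Lambda$, then for all $\theta$ and $f$,
\begin{gather}
\Big\|\int_{t_0}^\cdot(\cT f)_r\circ\Phi_r\,dr\Big\|_{I,C^\beta}\leq C\eta^\gamma\cA_{t_1}(f),\label{avg}\\
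\|J-\Id\|_{I,C^\beta}+\|J^{-1}-\Id\|_{I,C^\beta}\leq C\Lambda\eta^\gamma .\label{jac}
\end{gather}
\end{lemma}

\begin{proof}
Suppose first that, with $|J|$ the operator norm,
\begin{equation}\label{boot}
|J|+|\partial_\theta\Phi|\leq2\quad\text{on }I\times\cO .
\end{equation}
For $s<s'$ in $I$, view $g=\int_s^{s'}(\cT\Delta_Nf)_r\circ\Phi_r\,dr$ as a function on $\cO$. Since $X^\theta_{t_0}$ preserves the measure, and by \eqref{boot},
\[
\|g\|_{L^m(\cO)}\leq N^{-\eps}(s'-s)^\gamma\cA_{t_1}(f),\qquad\|g\|_{C^1(\cO)}\leq CN^{\mu+1}(s'-s)\cA_{t_1}(f).
\]
Comparing $g$ with its averages on balls of radius $\ell\in(0,1]$ shows that
\[
\|g\|_{C^\beta(\cO)}\leq C\big(\ell^{-\beta-(d+1)/m}\|g\|_{L^m(\cO)}+\ell^{1-\beta}\|g\|_{C^1(\cO)}\big).
\]
Take $\ell=N^{-(2\mu+4)}$. By \eqref{beta}, the right-hand side is at most $C(N^{-\eps/2}+N^{-1})(s'-s)^\gamma\cA_{t_1}(f)$. Summing over $N$ gives \eqref{avg}.

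In particular, $A=\int_{t_0}^\cdot\nabla v^\theta\circ\Phi\,dr$ and $A'=\int_{t_0}^\cdot(\partial_\theta v^\theta)\circ\Phi\,dr$ have norm $\|\cdot\|_{I,C^\beta}$ at most $C\Lambda\eta^\gamma$. We have
\[
J=\Id+\int_{t_0}^\cdot dA\,J,\qquad\partial_\theta\Phi=A'+\int_{t_0}^\cdot dA\,\partial_\theta\Phi .
\]
If $\Lambda\eta_\Lambda^\gamma$ is small enough, \eqref{young} gives $\|J-\Id\|_{I,C^\beta}+\|\partial_\theta\Phi\|_{I,C^\beta}\leq C\Lambda\eta^\gamma$. A Neumann series then gives \eqref{jac}, and \eqref{boot} holds with $3/2$ in place of $2$.

The left-hand side of \eqref{boot} is continuous and equals $1$ at time $t_0$. Applying the above on $[t_0,t]$ for $t\leq t_1$, we see that it never reaches $2$. So \eqref{boot} does hold.
\end{proof}

\subsection{The Cauchy problem for the linear equation}\label{sec:lin}

We drop the index $\theta$ when it is fixed. Consider finite families $G=(G_j)$ of divergence-free vector fields solving
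\begin{equation}\label{sys}
\partial_tG_j+\Pi\Big(v\cdot\nabla G_j+\sum_lc_{jl}G_l+g_j\Big)=0,
\end{equation}
where each $c_{jl}$ is a fixed linear combination of the entries of $\nabla v$, and $g$ is continuous in time and smooth in space. Since $v$ is smooth in space, the classical energy method gives, for smooth data, a unique solution in $C^1([0,T];C^\infty)$, forward and backward in time.

We denote by $U^\theta_{t,s}$ the propagator, from time $s$ to time $t$, of
\[
\partial_tw+\Pi(v^\theta\cdot\nabla w)=0 .
\]
It extends to an orthogonal operator on $\Ld$, whose adjoint is $U^\theta_{s,t}$.

\begin{lemma}\label{lem:lag}
After decreasing $\eta_\Lambda$, the following holds in the setting of Lemma \ref{lem:flow}. For $E\in\{L^2,C^\beta\}$, every smooth solution of \eqref{sys} and every $s\in I$,
\begin{gather}
\sup_{t\in I}\|G_t\|_E+\|G\circ\Phi\|_{I,E}\leq C\|G_s\|_E+C\Big\|\int_{t_0}^\cdot g_r\circ\Phi_r\,dr\Big\|_{I,E},\label{lag}\\
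\sup_N|G|_{N,I}\leq C\Lambda\eta^{-1/2}\|G\circ\Phi\|_{I,L^2}.\label{eul}
\end{gather}
\end{lemma}

\begin{proof}
\textbf{Step 1.} Let $Y=G\circ\Phi$ and $F=\int_{t_0}^\cdot(cG+g)\circ\Phi\,dr$. By \eqref{young} and \eqref{avg},
\[
\|F\|_{I,E}\leq C\Lambda\eta^\gamma\|Y\|_{I,E}+\Big\|\int_{t_0}^\cdot g\circ\Phi\,dr\Big\|_{I,E}.
\]
Equation \eqref{sys} says that $\partial_t(Y_j+F_j)=-(\nabla p_j)\circ\Phi$ for some periodic function $p_j$. So $J^\top\partial_t(Y_j+F_j)=-\nabla(p_j\circ\Phi)$ is annihilated by $\Pi$. On the other hand, $\det J=1$, so that $\dv(J^{-1}Y_j)=(\dv G_j)\circ\Phi=0$. These two facts can be written as
\[
\Pi Y_t=\Pi\Big(Y_s-\int_s^t(J^\top-\Id)\,dY-\int_s^tJ^\top dF\Big),\qquad QY_t=Q\big((\Id-J_t^{-1})Y_t\big).
\]
Add the two identities, and use \eqref{young}, \eqref{jac} and the boundedness of $\Pi$ and $Q$ on $E$. We get
\[
\|Y\|_{I,E}\leq C\big(\|Y_s\|_E+\Lambda\eta^\gamma\|Y\|_{I,E}+\|F\|_{I,E}\big).
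\]
The terms containing $\Lambda\eta^\gamma$ are absorbed if $\eta_\Lambda$ is small. Finally, $\|Y_t\|_E$ and $\|G_t\|_E$ are comparable, since $\Phi_t$ is measure-preserving and uniformly bi-Lipschitz. This proves \eqref{lag}.

\textbf{Step 2.} Let $\varphi_N$ be the kernel of $\Delta_N$, so that
\[
\Delta_NG_t(x)=\int\varphi_N(x-\Phi_t(x'))\,Y_t(x')\,dx' .
\]
Take $t,t'\in I$ with $|t-t'|\leq h_N$. By \eqref{hN}, $\lambda:=N\|\Phi_t-\Phi_{t'}\|_\infty\leq\Lambda N^{-\kappa}$. If $\lambda\leq1$, then
\[
|\varphi_N(x-\Phi_t(x'))-\varphi_N(x-\Phi_{t'}(x'))|\leq C\lambda N^d\big(1+N\operatorname{dist}(x,\Phi_t(x'))\big)^{-d-1}.
\]
As $\Phi_t$ preserves the measure, Schur's test shows that this difference of kernels has operator norm at most $C\lambda$ on $L^2$. The same bound is trivial if $\lambda>1$. Hence
\[
\|\Delta_N(G_t-G_{t'})\|_2\leq\big(C\Lambda N^{-\kappa}+(|t-t'|/\eta)^\gamma\big)\|Y\|_{I,L^2}.
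\]
Since $|t-t'|\leq\eta$, we have $(|t-t'|/\eta)^\gamma\leq(h_N/\eta)^{1/2}=\eta^{-1/2}N^{-\kappa}$. This gives \eqref{eul}.
\end{proof}

The sources we meet are sums of products $g=(\cT f)\,G'$. For these, \eqref{young} and \eqref{avg} give
\begin{equation}\label{source}
\Big\|\int_{t_0}^\cdot g_r\circ\Phi_r\,dr\Big\|_{I,L^2}\leq C\eta^\gamma\cA_{t_1}(f)\,\|G'\circ\Phi\|_{I,L^2}.
\end{equation}

\begin{prop}\label{prop:lin}
Suppose that $\Xi_t\leq\Lambda$, and let $\phi\in\Ld$.
\begin{itemize}
\item[(a)] For $s,s'\leq t$, $E\in\{L^2,C^\beta\}$ and smooth $\phi$, we have $\|\nabla U^\theta_{s,s'}\phi\|_E\leq C_\Lambda\|\nabla\phi\|_E$. Consequently, for all $\phi\in\Ld$ and all $L,N$,
\begin{equation}\label{tail}
\sup_{s\leq t}\|(1-S_N)U^\theta_{s,0}\phi\|_2\leq\|(1-S_L)\phi\|_2+C_\Lambda\frac LN\|\phi\|_2 .
\end{equation}
\item[(b)] Let $n\geq1$. If also $\cA_t(\nabla^jS_Ma)\leq\Lambda$ for $2\leq j\leq n$, then
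\[
\sup_{s\leq t}\|U^0_{s,0}\phi\|_{H^n}+\|U^0_{\cdot,0}\phi\|_{\cS_t^n}\leq C_{\Lambda,n}\|\phi\|_{H^n}.
\]
\item[(c)] Let $\eta\leq\eta_\Lambda$ and $s_j=j\eta\wedge t$. Set $\delta_0=0$ and $\delta_j=\cA_{s_j}(S_M(\tilde a-a))$ for $j\geq1$. Then, for $1\leq j\leq\lceil T/\eta\rceil$,
\[
\|(U^1_{\cdot,0}-U^0_{\cdot,0})\phi\|_{\cS^{-1}_{s_j}}\leq\big(C\Lambda\eta^{\gamma-1/2}\delta_j+C_{\Lambda,\eta}\,\delta_{j-1}\big)\|\phi\|_2 .
\]
\item[(d)] Let $w\in\cK_R$ solve $\partial_tw+\Pi\dv(\cT a\otimes w+\cR)=0$ on $[0,t]$, and let $\|\phi\|_2\leq R$. With $q=\mu+1+\kappa$, we have $\|w-U^0_{\cdot,0}\phi\|_{\cS_t^{-1}}\leq C_\Lambda(e'\wedge1)^{1/q}$, where
\[
e'=\|w_0-\phi\|_2+\int_0^t\big(\|\cR_r\|_1+\|(1-S_M)a_r\|_2\big)\,dr .
\]
The same holds with $(\tilde a,U^1)$ in place of $(a,U^0)$.
\end{itemize}
\end{prop}

\begin{proof}
In (a), (b) and (c), we may assume by density that $\phi$ is smooth.

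\textbf{Proof of (a).} If $w=U_{\cdot,s'}\phi$, then $G_j=\partial_jw$ solves \eqref{sys} with $c_{jl}=\partial_jv^l$ and $g=0$. Cover $[0,t]$ by at most $\lceil T/\eta_\Lambda\rceil$ intervals of length at most $\eta_\Lambda$, and iterate \eqref{lag}. For \eqref{tail}, write $\phi=(1-S_L)\phi+S_L\phi$ and use $\|(1-S_N)w\|_2\leq N^{-1}\|\nabla w\|_2$.

\textbf{Proof of (b).} Let $w=U^0_{\cdot,0}\phi$ and $0\leq i\leq n$. By the Leibniz rule, $G=\nabla^iw$ solves a system \eqref{sys}. Its source is a sum of products of components of $\cT\nabla^jS_Ma$ and $\nabla^{i+1-j}w$, with $2\leq j\leq i$. In particular it involves only derivatives of $w$ of order at most $i-1$. Use the same covering as in (a). By \eqref{lag}, \eqref{source} and induction on $i$, we get $\|\nabla^iw\circ\Phi\|_{I,L^2}\leq C_{\Lambda,n}\|\phi\|_{H^n}$ on each interval of the covering. We conclude with \eqref{eul}.

\textbf{Proof of (c).} Let $w=U^\theta_{\cdot,0}\phi$, which is smooth in $\theta$, and $\dot v=\partial_\theta v^\theta=\cT S_M(\tilde a-a)$. The derivative $\dot w=\partial_\theta w$ is the solution of
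\[
\partial_t\dot w+\Pi(v\cdot\nabla\dot w+\dot v\cdot\nabla w)=0,\qquad\dot w_0=0 .
\]
Let $\Psi=(\Psi_i)_{i\leq d}$ solve the following system of the form \eqref{sys}, with zero initial value:
\[
\partial_t\Psi_i+\Pi\Big(v\cdot\nabla\Psi_i-\sum_l\partial_lv^i\,\Psi_l+\dot v^iw\Big)=0 .
\]
Since $\dv v=\dv\dot v=0$, we have
\[
\sum_i\partial_i\Big(v\cdot\nabla\Psi_i-\sum_l\partial_lv^i\,\Psi_l+\dot v^iw\Big)=v\cdot\nabla\dv\Psi+\dot v\cdot\nabla w .
\]
Hence $\dot w=\dv\Psi$.

Let $I_j=[s_{j-1},s_j]$, $\psi_j=\|\Psi\circ\Phi\|_{I_j,L^2}$ and $\psi_0=0$. By \eqref{lag}, $\|w\circ\Phi\|_{I_j,L^2}\leq C\|\phi\|_2$. So \eqref{lag} and \eqref{source} give
\[
\psi_j\leq C\psi_{j-1}+C\eta^\gamma\delta_j\|\phi\|_2 .
\]
As $(\delta_j)$ is non-decreasing, it follows that $\psi_1+\dots+\psi_j\leq(C\eta^\gamma\delta_j+C_\eta\delta_{j-1})\|\phi\|_2$. By \eqref{eul} and subadditivity,
\[
\|\dot w\|_{\cS^{-1}_{s_j}}\leq C\|\Psi\|_{\cS^0_{s_j}}\leq C\Lambda\eta^{-1/2}(\psi_1+\dots+\psi_j).
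\]
It remains to integrate over $\theta\in[0,1]$.

\textbf{Proof of (d).} Fix $s\leq t$ and a smooth divergence-free field $\zeta$. Test the equation of $w$ against $r\mapsto U^0_{r,s}\zeta$. This is legitimate for each sample, since the test function is $C^1$ in time and smooth in space. We obtain
\[
\langle w_s-U^0_{s,0}w_0,\zeta\rangle=\int_0^s\big\langle\cT(1-S_M)a_r\otimes w_r+\cR_r,\nabla U^0_{r,s}\zeta\big\rangle\,dr .
\]
By (a), $\|\nabla U^0_{r,s}\zeta\|_\infty\leq C_\Lambda\|\zeta\|_{C^2}$. Let $D=w-U^0_{\cdot,0}\phi$ and take $\zeta=\Delta_N^2D_s$. Bernstein's inequality gives $\|\Delta_ND_s\|_2\leq C_\Lambda N^{\mu+1}e'$, and so $|D|_{N,[0,t]}\leq C_\Lambda N^qe'$. We also have $|D|_{N,[0,t]}\leq C$, by \eqref{inK}. Finally, $N^{-1}\min(1,N^qe')\leq(e'\wedge1)^{1/q}$ for every $N$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:path}}

The two theorems are proved together. Under Assumption \ref{A2}, probabilistic statements refer to the one-point space, and so are deterministic. We begin with a stability estimate.

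\begin{prop}\label{prop:stab}
Let $y^\pm,\tilde y^\pm\in\cK_R$, and let $\tau\leq T$ be a stopping time. Suppose that $y$ and $\tilde y$ have stresses $\cR$ and $\tilde\cR$ on $[0,\tau]$. Set
\[
e=\|y_0-\tilde y_0\|_2+\int_0^\tau\big(\|\cR_r\|_1+\|\tilde\cR_r\|_1\big)\,dr .
\]
Then, for all $\lambda>0$ and $\Lambda\geq1$,
\[
\P\big(\|\tilde y-y\|_{\cS^{-1}_\tau}>\lambda\big)\leq\frac C\Lambda+\frac{C_\Lambda}\lambda\big\|(e\wedge1)^{1/q}\big\|_{L^m(\Omega)} .
\]
\end{prop}

\begin{proof}
Fix $M$. For each sign, apply the construction of Section \ref{sec:flow} with $\cT=\cT_\pm$ and $(a,\tilde a)=(y^\mp,\tilde y^\mp)$. This gives processes $\Xi^\pm$ and propagators $U^{\theta,\pm}$. We may assume that $\Lambda$ exceeds the deterministic bound on $\Xi_0^\pm$. Let
\[
\tau'=\tau\wedge\inf\{t:\Xi_t^+\vee\Xi_t^-\geq\Lambda\}.
\]
By continuity $\Xi^\pm_{\tau'}\leq\Lambda$, and by Lemma \ref{lem:prob}, $\P(\tau'<\tau)\leq C/\Lambda$. We decompose
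\[
\tilde y^\pm-y^\pm=(U^{1,\pm}_{\cdot,0}-U^{0,\pm}_{\cdot,0})y_0^\pm+\big(\tilde y^\pm-U^{1,\pm}_{\cdot,0}y_0^\pm\big)-\big(y^\pm-U^{0,\pm}_{\cdot,0}y_0^\pm\big).
\]
By Proposition \ref{prop:lin}(d), the last two terms are bounded in $\cS^{-1}_{\tau'}$ by $C_\Lambda(e_M\wedge1)^{1/q}$, where
\[
e_M=e+\int_0^T\big(\|(1-S_M)y_r\|_2+\|(1-S_M)\tilde y_r\|_2\big)\,dr .
\]
Let $\Gamma_0=0$, and for $j\geq1$ let $\Gamma_j$ be the $L^m(\Omega)$ norm of $\|\tilde y-y\|_{\cS^{-1}_{j\eta\wedge\tau'}}$. It is finite, since the fields are in $\cK_R$. Apply Proposition \ref{prop:lin}(c) with $t=\tau'$ to the first term. By \eqref{Af}, $\|\delta_j\|_{L^m(\Omega)}\leq C\Lambda\Gamma_j$. Therefore
\[
\Gamma_j\leq C\Lambda^2\eta^{\gamma-1/2}\,\Gamma_j+C_{\Lambda,\eta}\Gamma_{j-1}+C_\Lambda\big\|(e_M\wedge1)^{1/q}\big\|_{L^m(\Omega)} .
\]
Since $\gamma>1/2$, we can fix $\eta\le\eta_\Lambda$, independently of $M$, so that the first coefficient is at most $1/2$. An induction on $j$ gives $\Gamma_{\lceil T/\eta\rceil}\leq C_\Lambda\|(e_M\wedge1)^{1/q}\|_{L^m(\Omega)}$. Markov's inequality then proves the claim with $e_M$ in place of $e$. Let $M\to\infty$ and use dominated convergence.
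\end{proof}

Letting first $e\to0$ and then $\Lambda\to\infty$, we obtain the form in which this is used: \emph{for fixed $R$, if $e\to0$ in probability, then $\|\tilde y-y\|_{\cS_\tau^{-1}}\to0$ in probability}. In that case $S_N(\tilde y-y)\to0$ in probability in $C([0,\tau];L^2)$, for every $N$.

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:path}]
Translations act isometrically and strongly continuously on Sobolev spaces. So it suffices to prove the statements for $y$.

\medskip\noindent\textbf{Step 1: uniqueness.} Let $y,\tilde y$ be weak solutions with datum $y_0$. For $R_0>\|y_0\|_2$, set
\[
\tau=T\wedge\inf\{t:\|y_t\|_2\vee\|\tilde y_t\|_2>R_0\}.
\]
By weak continuity, the norms are lower semicontinuous in time. Hence $\tau$ is a stopping time, and both norms are at most $R_0$ on $[0,\tau]$. As in \eqref{inK}, the fields stopped at $\tau$ belong to some $\cK_R$. Proposition \ref{prop:stab} with $e=0$ gives $y=\tilde y$ on $[0,\tau]$. Weakly continuous paths are bounded, so almost surely $\tau=T$ for $R_0$ large.

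\medskip\noindent\textbf{Step 2: existence.} Consider the regularized system
\[
\partial_ty^{M,\pm}+\Pi\dv\big(\cT_\pm S_My^{M,\mp}\otimes y^{M,\pm}\big)=0,\qquad y_0^M=y_0 .
\]
Given a pair $a$ of divergence-free fields with $\|a_t\|_2\leq\|y_0\|_2$, let $w$ solve the linear equations with transporting fields $\cT_\pm S_Ma^\mp$ and datum $y_0$. Then $\|w_t\|_2=\|y_0\|_2$. For fixed $M$, these fields are bounded in every $C^n$ by deterministic constants. Testing against the backward propagator, as in Proposition \ref{prop:lin}(d), gives for two such pairs
\[
\|w_t-\tilde w_t\|_{H^{-1}}\leq C_M\int_0^t\|a_r-\tilde a_r\|_{H^{-1}}\,dr .
\]
So Picard's iteration converges to a solution $y^M$, adapted to the filtration of $W$.

We have $y^{M,\pm}=U_{\cdot,0}y_0^\pm$ for the choice $a=\tilde a=y^{M,\mp}$. Thus $y^M\in C([0,T];L^2)$ and $\|y_t^{M,\pm}\|_2=\|y_0^\pm\|_2$. By \eqref{inK}, $y^{M,\pm}\in\cK_R$ with $R$ depending only on $\|y_0\|_2$. Lemma \ref{lem:prob} and \eqref{tail} give, uniformly in $M$,
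\begin{equation}\label{tailp}
\P\Big(\sup_{t\leq T}\|(1-S_N)y_t^{M,\pm}\|_2>\|(1-S_L)y_0^\pm\|_2+C_\Lambda\frac LN\Big)\leq\frac C\Lambda .
\end{equation}
Choosing $\Lambda$ and $L$ large, and then $N$ large, we see that $\sup_t\|(1-S_N)y_t^M\|_2\to0$ in probability as $N\to\infty$, uniformly in $M$.

The stress of $y^M$ is $-\cT_\pm(1-S_M)y^{M,\mp}\otimes y^{M,\pm}$. It therefore tends to $0$ in probability in $L^1$. By Proposition \ref{prop:stab} for the low frequencies and \eqref{tailp} for the high ones, $(y^M)$ is Cauchy in probability in $C([0,T];L^2)$. Its limit $y$ solves \eqref{eqy} and is adapted to the completed filtration of $W$. It conserves $\|y^\pm\|_2^2=\|u\|_2^2+\|b\|_2^2\pm2\int u\cdot b\,dx$. This proves (i).

\medskip\noindent\textbf{Step 3: continuity.} Estimate \eqref{tailp} passes to the limit $y$. Along a sequence of data converging in $L^2$, one $R$ suffices, and $\|(1-S_L)y_0\|_2\to0$ uniformly as $L\to\infty$. So the high frequencies of the solutions are uniformly small in probability. The low frequencies converge by Proposition \ref{prop:stab}. This proves (ii).

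\medskip\noindent\textbf{Step 4: regularity.} We show by induction on $n$ that $y_0\in H^n$ implies
\begin{equation}\label{reg}
\sup_{t\leq T}\|y_t\|_{H^n}+\|y\|_{\cS^n_T}<\infty\quad\text{almost surely.}
\end{equation}
This holds for $n=0$. Assume it for $n-1$, let $y_0\in H^n$, and take $a=\tilde a=y^\mp$ and $\cT=\cT_\pm$.

For $2\leq j\leq n$, the field $f=\nabla^jS_Ma$ satisfies $\|f\|_{\cS_t^{-1}}\leq C\|y\|_{\cS_t^{n-1}}$. So the continuous non-decreasing process $\Upsilon_t\|f\|_{\cS_t^{-1}}$ is bounded by a constant at $t=0$ and bounded in probability at $t=T$, uniformly in $M$. Stopping it at a large level and using \eqref{Af}, we find that $\cA_T(f)$ is bounded in probability, uniformly in $M$. So is $\Xi_T$.

By Proposition \ref{prop:lin}(b), the norm in \eqref{reg} of $w^M=U^0_{\cdot,0}y_0^\pm$ is then bounded in probability, uniformly in $M$. By Proposition \ref{prop:lin}(d), $w^M\to y^\pm$ in $\cS_T^{-1}$ in probability, hence almost surely along a subsequence. The norm in \eqref{reg} is lower semicontinuous for this convergence. Fatou's lemma gives \eqref{reg}. For smooth data, continuity in time with values in every $H^n$ follows by interpolation. This proves (iii).

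\medskip\noindent\textbf{Step 5: vanishing viscosity.} Let $y^\nu$ correspond to a Leray solution with $\nu_1,\nu_2\leq1$. Then $\|y^\nu_t\|_2\leq\|y_0\|_2=\|y_t\|_2$. The dissipative terms contribute at most $CN^2\leq CN^\mu$ to $\|\partial_t\Delta_Ny^\nu\|_2$. So $y^{\nu,\pm}\in\cK_R$ with $R$ independent of $\nu$.

By the energy inequality, the $L^1$ norm of the stress is at most $C\sqrt{\nu_1+\nu_2}$. Proposition \ref{prop:stab} shows that $S_N(y^\nu-y)\to0$ in probability in $C([0,T];L^2)$, for each $N$. Moreover,
\[
\|y_t-y_t^\nu\|_2^2\leq2\langle y_t-y_t^\nu,y_t\rangle\leq C\|S_N(y_t-y_t^\nu)\|_2+C\|(1-S_N)y_t\|_2 .
\]
As $y\in C([0,T];L^2)$, the last term tends to $0$ uniformly in $t$ when $N\to\infty$. Hence $y^\nu\to y$ in probability in $C([0,T];L^2)$. The dissipated energy is at most $\frac12(\|y_T\|_2^2-\|y_T^\nu\|_2^2)$, which tends to $0$ in probability. This proves (iv).
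\end{proof}

\section{Proof of Theorem \ref{thm:IT}}\label{sec:IT}

Denote the integral by $\mathcal I$, and set
\[
\Gamma=N^{d/2}\big(1+[\xi]_{\alpha,[0,\tau]}\big)|f|_{N,[0,\tau]} .
\]
We may assume that $\Gamma\in L^m(\Omega)$. By Bernstein's inequality, $|\mathcal I|\leq C\Gamma(t-s)$, which is the case $\vartheta=\kappa$. By taking geometric means, it suffices to prove the case $\vartheta=0$:
\begin{equation}\label{goal}
\|\mathcal I\|_{L^m(\Omega)}\leq CN^{-\kappa}(t-s)^{1/2}\|\Gamma\|_{L^m(\Omega)} .
\end{equation}
This follows from the first bound if $N=1$ or $t-s\leq2h_N$. So we assume that $N\geq2$ and $t-s>2h_N$.

\medskip\noindent\textbf{Step 1: freezing.} If $r'\leq r\leq\tau$ and $r-r'\leq h_N$, then Bernstein's inequality and \eqref{hN} give
\begin{equation}\label{freeze}
\big|\Delta_Nf_r(\xi_r\mp2W_r)-\Delta_Nf_{r'}(\xi_{r'}\mp2W_r)\big|\leq C\Gamma\,(N^{-\kappa}+Nh_N^\alpha)\leq C\Gamma N^{-\kappa}.
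\end{equation}
The frozen integrand has the form
\begin{equation}\label{fourier}
\Delta_Nf_{r'}(\xi_{r'}\mp2W_r)=\sum_{N/2\leq|k|\leq2N}c_k(r')\,e^{\mp2ik\cdot W_r},
\end{equation}
where the $c_k(r')$ are $\mathcal F_{r'}$-measurable, and $\sum_k|c_k(r')|\leq C\Gamma$ on $\{r'\leq\tau\}$.

\medskip\noindent\textbf{Step 2: proof under Assumption \ref{A1}.} Let $h=h_N/2$, $r_i=s+ih$ and $n=\lfloor(t-s)/h\rfloor$. For $1\leq i\leq n-1$, set
\[
D_i=\mathbf 1_{\{r_{i-1}<\tau\}}\int_{r_i}^{r_{i+1}}\Delta_Nf_{r_{i-1}}(\xi_{r_{i-1}}\mp2W_r)\,dr .
\]
Then $D_i$ is $\mathcal F_{r_{i+1}}$-measurable and $|D_i|\leq C\Gamma h$.

We compare $\mathcal I$ with $\sum_iD_i$. For $r\in[r_1,r_n]$ with $r\leq\tau$, we use \eqref{freeze}. The other contributing times lie in $[s,r_1]\cup[r_n,t]\cup[\tau,\tau+2h]$, a set of measure at most $4h$. Hence
\begin{equation}\label{e1}
\Big|\mathcal I-\sum_iD_i\Big|\leq C\Gamma\big(N^{-\kappa}(t-s)+h\big)\leq C\Gamma N^{-\kappa}(t-s)^{1/2}.
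\end{equation}

For $r\geq r_i$ and $|k|\geq N/2$, Relation \eqref{lnd} and the condition $2\kappa H<1$ give
\[
\big|\E_{r_{i-1}}e^{\mp2ik\cdot W_r}\big|\leq\exp\big(-cN^{2(1-2\kappa H)}\big)\leq CN^{-\kappa}.
\]
By \eqref{fourier}, $|\E_{r_{i-1}}D_i|\leq C\Gamma hN^{-\kappa}$, and so
\begin{equation}\label{e2}
\sum_i|\E_{r_{i-1}}D_i|\leq C\Gamma N^{-\kappa}(t-s).
\end{equation}

The variables $D_i-\E_{r_{i-1}}D_i$ with $i$ even form a martingale difference sequence, and so do those with $i$ odd. Each is bounded by $C\Gamma h$. Burkholder's inequality gives
\begin{equation}\label{e3}
\Big\|\sum_i(D_i-\E_{r_{i-1}}D_i)\Big\|_{L^m(\Omega)}\leq C\sqrt n\,h\,\|\Gamma\|_{L^m(\Omega)}\leq CN^{-\kappa}(t-s)^{1/2}\|\Gamma\|_{L^m(\Omega)} .
\end{equation}
Estimates \eqref{e1}, \eqref{e2} and \eqref{e3} prove \eqref{goal}.

\medskip\noindent\textbf{Step 3: proof under Assumption \ref{A2}.} Now $\tau$ is a number, and replacing $s,t$ by $s\wedge\tau,t\wedge\tau$ from the start, we may assume that $t\leq\tau$. Cut $[s,t]$ into intervals $I$ with lengths between $h_N/2$ and $h_N$, and freeze at the left end of each. By \eqref{fourier} and $\rho=2\kappa$, the frozen integral over $I$ is at most
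\[
C\Gamma N^{-2\kappa}|I|^{1/2}\leq C\Gamma N^{-\kappa}|I| .
\]
By \eqref{freeze}, the freezing error obeys the same bound. Summing over $I$ gives $|\mathcal I|\leq C\Gamma N^{-\kappa}(t-s)$, which implies \eqref{goal}. \hfill$\square$

\end{document}
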